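\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ee}{\mathsf{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\av}{av}

\title{Subfactors of bounded index have bounded supertransitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the supertransitivity problem for subfactors in every bounded range of indices. For each $C>4$ there is an integer $k$ such that a subfactor with index in $(4,C]$ whose principal graph agrees with $A_\infty$ up to depth $k$ has principal graph $A_\infty$. The proof combines a spectral gap, obtained from convolution squares of central states, with the arithmetic of Frobenius--Schur indicators and a coupling argument.
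\end{abstract}

\maketitle

\section{Introduction}

A sufficiently transitive finite permutation group is symmetric or alternating. For a finite index subfactor, the counterpart of the symmetric group is the Temperley--Lieb planar algebra $TL$, which is contained in the standard invariant $P$. Following Jones \cite{J2}, the subfactor is called \emph{$k$-supertransitive} if $P_j=TL_j$ for all $j\leq k$, that is, if its principal graph begins with a chain of length $k$. Below index $4$ the graphs $D_{2m}$ give arbitrarily large finite supertransitivity. Above index $4$ the largest known finite value is $7$, attained by the extended Haagerup subfactor \cite{BMPS}. Whether it can be arbitrarily large is a problem going back to Jones (see \cite{J2}, \cite{JMS}). We study it in the form in which it arises in the classification of subfactors by index:
\begin{itemize}
\item Given $C>4$, is there a bound on the supertransitivity of subfactors with index in $(4,C]$ and principal graph other than $A_\infty$?
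\end{itemize}

For $C\leq 5\frac14$ the answer follows from the complete classification \cite{JMS}, \cite{AMP}. To our knowledge, the results beyond this range concern particular shapes of graphs. Extending work of Asaeda and Yasuda \cite{AY}, Calegari, Morrison and Snyder \cite{CMS} bounded the length of the initial chain when the rest of the graph is a \emph{fixed finite} graph, and Calegari and Guo \cite{CG} allowed several legs of variable length. Families in which the graph may also be extended arbitrarily, known as weeds, have been treated case by case. Recently Bisch and Nicoara \cite{BN1}, \cite{BN2} proved that an irreducible subfactor of index greater than $4$ has principal graph $A_\infty$ if its annular multiplicities are bounded in infinitely many degrees. Our main result answers the question, and gives a criterion involving one degree only.

\begin{thm}\label{thm:main}
For every $C>4$ there is an integer $k(C)$ such that every $k(C)$-supertransitive subfactor with index in $(4,C]$ has principal graph $A_\infty$.
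\end{thm}

Nothing is assumed about depth, amenability or hyperfiniteness. In particular, in a bounded range of indices above $4$, only finitely many translates of any branching weed can occur. We do not compute $k(C)$, and we do not decide whether it can be taken independent of $C$.

The starting point is the method by which Freslon, Skalski and Wang \cite{FSW} classify tracial central states on free quantum groups. They rotate a word to relate the value of a state in one degree to its values in lower degrees. They then apply the same relation to convolution powers of the state, which forces certain exponential rates to coincide. Here the object to be rotated is the first element of $P$ outside $TL$. It embeds one Jones--Wenzl projection in a longer one, and comparing a central state with its convolution square along this embedding gives a uniform spectral gap.

In finite depth, the gap separates the index from its Galois conjugates, which leaves finitely many possible indices. Each of these is then handled using traces of rotations, a tool which also appears in \cite{BN1}, \cite{BN2}. Infinite depth is excluded by a coupling argument modelled on Ollivier's Bonnet--Myers theorem \cite{Oll}; see \cite{CL} for a similar use of curvature on distance-regular graphs.

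Section \ref{sec:prelim} fixes the notation and Section \ref{sec:gap} establishes the spectral gap. Sections \ref{sec:finite} and \ref{sec:infinite} treat finite and infinite depth respectively. The estimates on Jones--Wenzl projections needed in Section \ref{sec:infinite} are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

A $1$-supertransitive subfactor is irreducible, so its standard invariant is a subfactor planar algebra $P$ \cite{J1}, whose modulus $\delta$ is the square root of the index. Apart from $TL$, there are only ten of these with index in $(4,5)$ \cite{JMS}. We therefore assume throughout that
\[
5\leq\delta^2\leq C,\qquad P\neq TL,
\]
and we let $n$ be the least integer with $P_n\neq TL_n$. Our task is to bound $n$. Implied constants, and the meaning of ``large'', depend only on $C$ and on previously chosen parameters, never on $P$.

Write $\delta=q+q^{-1}$ with $q=e^{-h}<1$. Define polynomials by $U_0=1$, $U_1=x$ and $xU_k=U_{k+1}+U_{k-1}$, and put $[k+1]=U_k(\delta)$. Since $q\leq(\sqrt5-1)/2$, we have $1-q^2\geq q$ and $(1-q)^{-1}\leq3$. We also use
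\[
[k]\leq q[k+1],\qquad q^{-k}\leq[k+1]\leq \frac{q^{-k}}{1-q^2}.
\]

We regard projections in $P$ as objects, and write $X^k$ for $k$ parallel strands, so that $\End(X^k)=P_k$. The leftmost region of a diagram is unshaded, and the shading of a tensor factor is determined by its position. The even part $\cC$ is the rigid C$^*$-tensor category generated by $A=X^2$. The unnormalised trace $\Tr$ defines the dimension $d$ and the norms $\|\cdot\|_1$, $\|\cdot\|_2$. Bending inputs of a morphism into outputs preserves $\|\cdot\|_2$. For a non-zero projection $p$ we set $\tr_p(y)=\Tr(py)/\Tr(p)$, omitting $p$ when it is clear.

Let $f_k$ be the Jones--Wenzl projection, of trace $[k+1]$, and put $\tr_k=\tr_{f_k}$. The restriction of $\tr_k$ to any $j$ consecutive strands is $\tr_j$. A \emph{TL morphism} is a linear combination of Temperley--Lieb diagrams. Every TL endomorphism of $f_k$ is a scalar.

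An element of $P_k$ is \emph{uncappable} if joining any two cyclically adjacent boundary points gives zero. For $k\geq1$ these elements form a subspace $\cL_k$, on which rotation by two boundary points acts unitarily. The following is standard (compare \cite{J2}).

\begin{lem}\label{lem:basic}
For either shading:
\begin{itemize}
\item[(i)] if $1\leq k<n$, then $f_k$ is simple and $\cL_k=0$;
\item[(ii)] if $1\leq t\leq n$, there is an uncappable isometry $f_{n-t}\to f_{n+t}$;
\item[(iii)] if $k\geq n$, then $\dim\cL_k\leq C^{k-n+1}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) holds because $P_k=TL_k$ and $\cL_k\perp TL_k$. Let $S\in P_n$ be non-zero and orthogonal to $TL_n$. Capping $S$ gives an element of $P_{n-1}$ orthogonal to $TL_{n-1}$, so $S$ is uncappable. Rotating and bending $S$ gives a non-zero morphism $f_{n-t}\to f_{n+t}$, which is a multiple of an isometry since $f_{n-t}$ is simple. Finally, $\cL_k$ embeds in $\Hom(f_{n-1},f_{2k-n+1})$, whose dimension is at most $[2k-n+2]/[n]\leq\delta^{2(k-n+1)}$.
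\end{proof}

The \emph{depth} $\rho(Y)$ of a simple object is the least $k$ with $Y\subset X^k$. It is invariant under conjugation, and for simple $Z\subset Y\otimes Y'$ we have
\begin{equation}\label{eq:triangle}
|\rho(Y)-\rho(Y')|\leq\rho(Z)\leq\rho(Y)+\rho(Y').
\end{equation}
If $\rho(Y)\geq k$, following a geodesic in the principal graph gives a simple $Y_0$ with
\begin{equation}\label{eq:geodesic}
\rho(Y_0)=\rho(Y)-k,\qquad Y\subset Y_0\otimes f_k.
\end{equation}
For any object $W$, let $\rho_W\in\End(W)$ act by $\rho(Y)$ on the $Y$-isotypic part. If $W$ is a projection in $TL$, it decomposes into Jones--Wenzl projections by TL isometries, and we let $\lambda_W$ act by $k$ on these copies of $f_k$. Then $\rho_W$ and $\lambda_W$ commute and $\rho_W\leq\lambda_W$. We view them as random variables with respect to $\tr_W$. Writing $\lambda_{f_a\otimes f_b}=a+b-2i$, the Clebsch--Gordan rule gives
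\begin{equation}\label{eq:cancel}
\Pr(i\geq k)=\frac{[a-k+1][b-k+1]}{[a+1][b+1]}\leq q^{2k},\qquad 0\leq k\leq\min(a,b).
\end{equation}
In particular the mean of $i$ is at most $1$.

We also need the universal completion $C_u(\cC)$ of the fusion algebra, defined by Popa and Vaes \cite{PV}. In it $\|[Y]\|\leq d(Y)$, and the regular representation extends to it. A function $\varphi$ on $\Irr(\cC)$ is a \emph{cp-multiplier} if and only if $[Y]\mapsto d(Y)\varphi(Y)$ extends to a positive functional on $C_u(\cC)$. Products and complex conjugates of cp-multipliers are cp-multipliers (\cite{PV}, \cite[Section 2.2]{NY}). For the representation category of a compact quantum group, normalised cp-multipliers are the central states of \cite{FSW}, and their product is the convolution.

\section{Convolution squares and a spectral gap}\label{sec:gap}

In this section we fix $\epsilon\in(0,h/3]$ and put
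\[
\tau=2\cosh(h-\epsilon),\qquad \tau'=2\cosh(h-2\epsilon),\qquad \varphi_k=\frac{U_k(\tau)}{[k+1]}.
\]
All implied constants are independent of $\epsilon$. We begin by squaring the sequence $(\varphi_k)$.

\begin{lem}\label{lem:square}
There is $\beta\in\mathbb{R}$ such that $[k+1]\varphi_k^2=\beta U_k(\tau')+O(\epsilon^2)$, uniformly in $k$. Moreover $0<\varphi_{k+1}\leq(\tau/\delta)\varphi_k$.
\end{lem}

\begin{proof}
With $j=k+1$ we have
\[
[k+1]\varphi_k^2=\frac{\sinh h}{\sinh^2(h-\epsilon)}\left(\sinh(j(h-2\epsilon))+\frac{\sinh^2(j\epsilon)}{\sinh(jh)}\right).
\]
By convexity $\sinh(j\epsilon)\leq(3\epsilon/h)\sinh(jh/3)$, so the last fraction is at most $9\epsilon^2/h^2$. For the second claim, the functions $r_k=U_{k+1}/U_k$ satisfy $r_0=x$ and $r_k=x-1/r_{k-1}$. By induction they are positive and increasing on $[2,\infty)$. Hence $r_k(x)/x$ is non-decreasing there, and $r_k(\tau)/r_k(\delta)\leq\tau/\delta$.
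\end{proof}

\begin{prop}\label{prop:gap}
If $n$ is large, the spectrum of $[A]$ in $C_u(\cC)$ does not meet the interval $[4\cosh^2(2h/3),\delta^2)$.
\end{prop}

\begin{proof}
Suppose that $\tau^2$ is in the spectrum. We evaluate even polynomials in the fusion algebra by $x^2\mapsto[A]$, so that $U_k\mapsto[f_k]$ for even $k$. Choose a state on $C_u(\cC)$ which on these polynomials is evaluation at $\tau$, and let $\varphi$ be the corresponding cp-multiplier. The mean of $\varphi$ over the simple summands of $f_k$, weighted by dimension, is then $\varphi_k$.

Let $\Lambda$ be the state corresponding to $|\varphi|^2$. For even $k$,
\[
\Lambda(U_k)=[k+1]\varphi_k^2+D_k,\qquad D_k=\sum_{Y\subset f_k}d(Y)\,|\varphi(Y)-\varphi_k|^2,
\]
where summands are counted with multiplicity. We have $D_k=0$ for $k<n$, since $f_k$ is then simple.

We first bound $D_k$ from above. Let $r$ be the largest even integer such that $m=2r+4<n$, so that $m\geq n-4$, and put
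\[
p=\big((x^2-\tau'^2)(U_r-U_{r-2})\big)^2.
\]
For $0\leq i\leq3$ write $x^{2i}p=\sum_{k\leq m+2i}c_{ik}U_k$. The top coefficient is $1$. Since $(U_r-U_{r-2})^2=U_{2r}-U_{2r-2}+2$, we have $\sum_k|c_{ik}|=O(1)$. As $p(\tau')=0$, Lemma \ref{lem:square} gives
\begin{equation}\label{eq:moments}
\Lambda(x^{2i}p)=\sum_{m<k\leq m+2i}c_{ik}D_k+O(\epsilon^2).
\end{equation}
In particular $\Lambda(p)=O(\epsilon^2)$. Since $p$ is the square of a real even polynomial and $\Lambda$ is positive, $|\Lambda(x^{2i}p)|\leq\delta^{2i}\Lambda(p)$. Applying \eqref{eq:moments} for $i=1,2,3$ in turn, we obtain $D_k=O(\epsilon^2)$ for all even $k\leq n+2$.

For a lower bound, let $a$ be the largest even integer less than $n$, and let $b=2n-a\leq n+2$. By Lemma \ref{lem:basic} the simple object $f_a$ is a summand of $f_b$. Hence
\[
D_b\geq[a+1](\varphi_a-\varphi_b)^2\geq\frac{U_a(\tau)^2}{[a+1]}\Big(1-\frac\tau\delta\Big)^2\geq(1-q^2)e^{ah/3}\Big(1-\frac\tau\delta\Big)^2.
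\]
The quotient $(1-\tau/\delta)/\epsilon$ is bounded below by a positive constant. Thus $e^{ah/3}=O(1)$, which bounds $n$.
\end{proof}

\begin{rmk}
Positivity of pointwise products was used as an obstruction to the unitary categorification of fusion rings by Liu, Palcoux and Wu \cite{LPW}. The feature of the argument above is that it needs no information on the fusion rules beyond Lemma \ref{lem:basic}.
\end{rmk}

\section{Subfactors of finite depth}\label{sec:finite}

If $P$ has finite depth, then $\cC$ is a unitary fusion category, and $\delta^2=d(A)$ is a cyclotomic integer by \cite{ENO}. We show that Proposition \ref{prop:gap} leaves finitely many possibilities for this number, and then bound $n$ for each of them.

\subsection{Reduction to finitely many indices}

Let $\mu_M$ be the group of $M$-th roots of unity. For a cyclotomic number $z$, let $\av_M(z)$ be the average of its conjugates over $\Q(\mu_M)$. Write a root of unity as $\zeta=\zeta'\zeta''$, where the order $m'$ of $\zeta'$ is prime to $M$ and every prime dividing the order of $\zeta''$ divides $M$. Averaging $\zeta^a$ over the units $a\equiv1\pmod M$, and using the Chinese remainder theorem, we find
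\begin{equation}\label{eq:average}
\av_M(\zeta)=0\ \text{ if }\zeta''\notin\mu_M,\qquad |\av_M(\zeta)|\leq\frac1{\phi(m')}\ \text{ in all cases},
\end{equation}
where $\phi$ is Euler's function. In particular $\av_M(\zeta)\to0$ as the order of $\zeta$ tends to infinity.

Loxton's theorem \cite{Lox} says that a cyclotomic integer whose conjugates have modulus at most $C$ is a sum of a number of roots of unity bounded in terms of $C$. We combine it with the familiar equidistribution of torsion points (compare \cite{Bil}).

\begin{lem}\label{lem:isolated}
Let $\gamma>0$. There are only finitely many cyclotomic integers $z$ such that every conjugate $z'$ of $z$ satisfies $|z'|\leq C$, and $|z'-z|\geq\gamma$ unless $z'=z$.
\end{lem}

\begin{proof}
Suppose that $(z_j)$ is a sequence of distinct such numbers. After passing to a subsequence, $z_j$ is the sum of the coordinates of a torsion point $\zeta_j\in\mathbb{T}^k$, with $k$ fixed, and $\zeta_j\to\zeta$. By a diagonal argument we may assume that, for each $v\in\mathbb{Z}^k$, either $\zeta_j^v$ is eventually constant or its order tends to infinity. The vectors of the first kind form a subgroup $H$. As $H$ is finitely generated, all the constant values lie in some $\mu_M$.

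Let $\pi_j$ be the uniform measure on the Galois orbit of $\zeta_j$ over $\Q(\mu_M)$. By \eqref{eq:average}, the integral of the character $v$ against $\pi_j$ tends to $\zeta^v$ if $v\in H$, and to $0$ otherwise. So $\pi_j$ converges to the Haar probability measure of the coset $\zeta H^\perp$.

Let $\mathcal O$ be an open neighbourhood of $\zeta$ on which the sum of the coordinates varies by less than $\gamma$. Then $\liminf\pi_j(\mathcal O)>0$. For large $j$, an automorphism taking $\zeta_j$ into $\mathcal O$ must fix $z_j$, so $\pi_j(\mathcal O)\leq[\Q(\mu_M,z_j):\Q(\mu_M)]^{-1}$. The $z_j$ are thus algebraic integers of bounded degree with bounded conjugates. There are only finitely many of these, a contradiction.
\end{proof}

\subsection{Traces of rotations}

We now bound $n$ in terms of the index and its conductor.

\begin{prop}\label{prop:conductor}
Assume that $P$ has finite depth. Let $R>3\delta^2$ be an integer, and let $M$ be divisible by every prime at most $R$ and such that $\delta^2\in\Q(\mu_M)$. Then $n\leq RM+1$.
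\end{prop}

\begin{proof}
Let $\nu_k$ be the trace of the rotation by two boundary points on $P_k\cong\Hom(1,A^{\otimes k})$. This is the $k$-th Frobenius--Schur indicator of $A$. By Ng and Schauenburg \cite[Theorem 4.1]{NS},
\begin{equation}\label{eq:NS}
\nu_k=\sum_Zw_Z\theta_Z^k,\qquad w_Z=\frac{d(Z)\dim\Hom_\cC(Z,A)}{\dim\cC}.
\end{equation}
Here $Z$ runs over the simple objects of the Drinfeld centre, and the twists $\theta_Z$ are roots of unity by Vafa's theorem \cite{Vaf}. The weights are non-negative. Their sum is $\delta^2$, because the object of the centre induced from $A$ has dimension $d(A)\dim\cC$.

Multiplication by $[A]$ is given by an irreducible non-negative integer matrix. Its Perron--Frobenius eigenvalue $\delta^2$ is simple, and the eigenvector with entry $1$ at the unit object is $(d(Y))_Y$. Hence all dimensions in $\cC$, and so all weights $w_Z$, lie in $\Q(\delta^2)$.

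For $k<n$ the rotation permutes the basis of Temperley--Lieb diagrams. An invariant diagram contains an arc between adjacent points, and the rotations of this arc exhaust the boundary. Thus $\nu_1=1$, and $\nu_k=2$ for $2\leq k<n$.

Suppose that $n>RM+1$, and put $k_i=1+iM$ for $1\leq i\leq R$. These integers are pairwise coprime, since a common prime factor of $k_i$ and $k_j$ would divide $(i-j)M$, and hence $M$. Applying $\av_M$ to \eqref{eq:NS} gives
\[
1=\frac1R\sum_{i=1}^R\nu_{k_i}-\nu_1=\sum_Zw_Z\left(\frac1R\sum_{i=1}^R\av_M(\theta_Z^{k_i})-\av_M(\theta_Z)\right).
\]
If $\theta_Z\in\mu_M$, the bracket vanishes. Otherwise, by coprimality, $\theta_Z^{k_i}\in\mu_M$ for at most one $i$. By \eqref{eq:average} and the choice of $M$, every root of unity $\zeta\notin\mu_M$ satisfies $|\av_M(\zeta)|\leq1/R$. So the bracket has modulus at most $3/R$, and $1\leq3\delta^2/R$, a contradiction.
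\end{proof}

\begin{thm}\label{thm:finite}
If $P$ has finite depth, then $n$ is bounded in terms of $C$.
\end{thm}

\begin{proof}
The conjugates of $\delta^2$ are eigenvalues of $[A]$ in the regular representation. If $n$ is large, Proposition \ref{prop:gap} shows that those different from $\delta^2$ are at most $4\cosh^2(2h/3)$. The difference $\delta^2-4\cosh^2(2h/3)$ has a positive lower bound for $5\leq\delta^2\leq C$. By Lemma \ref{lem:isolated}, $\delta^2$ belongs to a finite set depending only on $C$. Proposition \ref{prop:conductor} applies to each element of this set.
\end{proof}

\section{Subfactors of infinite depth}\label{sec:infinite}

It remains to exclude infinite depth for large $n$. We will couple two random walks on the principal graph, started at distance $\ell$, so that on average they end closer together. The coupling comes from uncappable morphisms which shorten most of a Jones--Wenzl projection. Their construction controls one marginal, and the recurrence of the rotation controls the other. Put $c=1/(8C)$.

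\subsection{Shortening a Jones--Wenzl projection}

\begin{lem}\label{lem:short}
Let $\eta\in(0,1)$. If $T$ and $n$ are large integers, there is $m\in[n+T/2,n+2T]$ such that $\rho_{f_m}\leq m-2cT$ with probability at least $1-\eta$.
\end{lem}

\begin{proof}
Let $W_j=f_{n-1}\otimes X^{2j}$ and $s=(1-q^2)/(1+q^2)\geq1/\sqrt5$. The variable $\lambda_{W_T}$ is distributed as the position after $2T$ steps of a nearest-neighbour walk started at $n-1$. This walk moves up from $k$ with probability $[k+2]/(\delta[k+1])$, which decreases to $(1+s)/2$. Hence
\begin{equation}\label{eq:lambda}
n+(2s-2c)T\leq\lambda_{W_T}\leq n+2T
\end{equation}
with probability tending to $1$ as $T\to\infty$.

Since $f_{n-1}\subset f_{n+1}$, we have $\rho_{W_1}=\lambda_{W_1}-2$ with probability at least $\delta^{-2}\geq8c$. So for large $n$ we have $\tr(\rho_{W_1})\leq n-1+2s-12c$. Let $Y$ be simple with $\rho(Y)\geq n-1$, and embed it in $Y_0\otimes f_{n-1}$ as in \eqref{eq:geodesic}. By \eqref{eq:triangle}, $\rho_{Y\otimes X^2}$ is dominated by the compression of $\rho(Y_0)+1\otimes\rho_{f_{n-1}\otimes X^2}$. The partial trace of the last operator over $X^2$ is a scalar, as $f_{n-1}$ is simple. Therefore
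\[
\tr(\rho_{Y\otimes X^2})\leq\rho(Y)+2s-12c.
\]

Consider the Markov chain which moves from $Y$ to a simple summand of $Y\otimes X^2$, chosen according to dimension. Started at $f_{n-1}$, its depth at time $j$ has the law of $\rho_{W_j}$, and the depth changes by at most $2$ in each step. Put $a_j=\tr\big(e^{2c(\rho_{W_j}-n)}\big)$. Hoeffding's lemma gives
\[
a_{j+1}\leq e^{2c(2s-8c)}a_j+1,
\]
where the last term accounts for steps from depth at most $n-2$. Thus $a_T\leq(T+1)e^{2c(2s-8c)T}$. By Markov's inequality, $\rho_{W_T}\leq n+(2s-4c)T$ with probability tending to $1$.

For large $T$, this event and \eqref{eq:lambda} hold together with probability at least $1-\eta$. The same is then true conditionally on some value $m$ of $\lambda_{W_T}$, and the conditional law of $\rho_{W_T}$ is the law of $\rho_{f_m}$.
\end{proof}

The lemma provides morphisms from most of $f_m$ into fewer strands. In the Appendix we make them uncappable, at the cost of a bounded number of strands. The result is as follows.

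\begin{prop}\label{prop:family}
Let $\eta>0$, let $T$ be large, and then let $n$ be large. There are $L\in[n,n+3T]$ and finitely many non-zero uncappable morphisms $G_\alpha:X^L\to X^{L_\alpha}$ with $L_\alpha\leq L-cT$, such that $y\mapsto\sum_\alpha\Tr(G_\alpha yG_\alpha^*)$ is a state on $P_L$ at norm distance at most $\eta$ from $\tr_L$.
\end{prop}

\subsection{The coupling}

\begin{lem}\label{lem:coupling}
There is $T\geq30/c$, depending only on $C$, with the following property. For large $n$ there are positive even integers $K$, $\ell$ with $\ell<n$ and $K+\ell\leq n+3T$, and a state $\omega$ on $\End(W)$, where $W=f_K\otimes f_\ell\otimes f_K$, such that
\begin{itemize}
\item[(i)] $\omega=\tr_W$ on TL morphisms;
\item[(ii)] $\omega(\rho_W)\leq\ell+6-cT/2$;
\item[(iii)] $\omega-\tr_W$ has norm at most $c/30$ on each of $\End(f_K\otimes f_\ell)\otimes1$ and $1\otimes\End(f_\ell\otimes f_K)$.
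\end{itemize}
\end{lem}

\begin{proof}
We choose a large integer $I_0$, then a small $\eta$, and then a large $T$. Let $L$ and $G_\alpha$ be given by Proposition \ref{prop:family}. By Lemma \ref{lem:basic}, all $G_\alpha$ lie in $\bigoplus_{k=n}^{n+3T}\cL_k$, whose dimension is bounded independently of $n$. Apply Dirichlet's approximation theorem to the eigenvalues of the rotation by $4T$ points on this space. We get a positive multiple $N$ of $4T$, bounded independently of $n$, such that the rotation by $N$ points is within $\eta$ of the identity. For large $n$ we have $L+N\leq2n\leq L+L_\alpha$.

Number the boundary points of each $G_\alpha$ cyclically, its inputs being $1,\ldots,L$ from left to right. For $k\leq L+N$, let $G_{\alpha,k}:X^k\to X^{L+L_\alpha-k}$ be the same element with inputs $1,\ldots,k$, and put
\[
\Omega_k(y)=\sum_\alpha\Tr(G_{\alpha,k}\,y\,G_{\alpha,k}^*),\qquad y\in P_k.
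\]
These states are compatible under restriction to initial strands. The state $\Omega_k$ is supported on $f_k$, and on summands of depth at most $2L-cT-k$. By the choice of $N$, the restrictions of $\Omega_{L+N}$ to the two intervals of strands
\begin{equation}\label{eq:arcs}
[1,L]\quad\text{and}\quad[N+1,N+L]
\end{equation}
are both within $3\eta$ of $\tr_L$.

Put $\sigma=\lfloor cT/8\rfloor$ and $K=N+2\sigma$, and let $\ell$ be the even element of $\{L-N-4\sigma-1,\,L-N-4\sigma\}$. Then $0<\ell<n$, $K+\ell\leq L-2\sigma$ and $2K+\ell\leq L+N$. Decompose $W$ by TL isometries $w:f_{k(w)}\to W$, and define
\[
\omega(y)=\sum_wp_w\,\Omega_{k(w)}(w^*yw),\qquad p_w=\frac{[k(w)+1]}{d(W)}.
\]
This does not depend on the decomposition, since for each $k$ we sum over an orthonormal basis of the TL morphisms $f_k\to W$. Replacing $\Omega_k$ by $\tr_k$ in the formula gives $\tr_W$. If $y$ is a TL morphism then $w^*yw$ is a scalar, which proves (i).

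Write $k(w)=2K+\ell-2I(w)$. By \eqref{eq:cancel} used twice, $\sum_wp_wI(w)\leq2$. Since
\[
2L-cT-k(w)\leq\ell+2+4\sigma-cT+2I(w),
\]
we obtain (ii).

For (iii), let $y$ be a contraction in $\End(f_K\otimes f_\ell)\otimes1$. The terms with $I(w)>I_0$ contribute at most $4/I_0$ to $|\omega(y)-\tr_W(y)|$. Choose the decomposition so that $w=(w'\otimes1)\iota$, with TL isometries $w':f_a\to f_K\otimes f_\ell$ and $\iota:f_k\to f_a\otimes f_K$. We may assume that $\sigma\geq2I_0$. If $I(w)\leq I_0$, Lemma \ref{lem:local} shows that $w^*yw$ is within $O(C^{I_0}q^\sigma)$ of the compression to $f_k$ of an operator of norm at most $C^{I_0}$ acting on the first $K+\ell+\sigma$ strands. These strands lie in the first interval of \eqref{eq:arcs}. Hence
\[
|\omega(y)-\tr_W(y)|\leq4/I_0+O\big(C^{I_0}(\eta+q^\sigma)\big),
\]
with an absolute implied constant. For the other subalgebra we use the mirror decomposition. The last $K+\ell+\sigma$ strands of $f_k$ start at position $N+\sigma-2I(w)+1\geq N+1$, so they lie in the second interval of \eqref{eq:arcs}, and the same bound holds. It is at most $c/30$ for suitable successive choices of $I_0$, $\eta$ and $T$.
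\end{proof}

\begin{prop}\label{prop:infinite}
If $P$ has infinite depth, then $n$ is bounded in terms of $C$.
\end{prop}

\begin{proof}
Suppose that $n$ is large enough for Lemma \ref{lem:coupling}. For $Y\in\Irr(\cC)$ put $\Theta(Y)=\tr(\rho_{Y\otimes f_K})$, so that $|\Theta(Y)-\rho(Y)|\leq K$. We claim that, for simple $Y'$,
\begin{equation}\label{eq:contract}
Y'\subset Y\otimes f_\ell\quad\Longrightarrow\quad\Theta(Y')-\Theta(Y)\leq\ell-1.
\end{equation}

As $f_\ell$ is simple, Frobenius reciprocity gives an isometry $f_\ell\to\overline Y\otimes Y'$. Tensoring it with $f_K$ on both sides gives an isometry $\Gamma:W\to(f_K\otimes\overline Y)\otimes(Y'\otimes f_K)$. Put
\[
y=\Gamma^*(\rho_{f_K\otimes\overline Y}\otimes1)\Gamma,\qquad y'=\Gamma^*(1\otimes\rho_{Y'\otimes f_K})\Gamma.
\]
Then $y'-y\leq\rho_W$ by \eqref{eq:triangle}. Taking partial traces over the outer copies of $f_K$, and using that $Y$ and $Y'$ are simple, we get $\tr_W(y)=\Theta(Y)$ and $\tr_W(y')=\Theta(Y')$.

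Let $K_0=\min(K,n-1-\ell)$. In the definition of $y'$, replace $\rho_{Y'\otimes f_K}$ by the compression of $\rho_{Y'\otimes X^{K_0}}\otimes1$. This changes $y'$ by an element of $1\otimes\End(f_\ell\otimes f_K)$ of norm at most $K-K_0\leq3T+1$. The new operator is a TL morphism, being the compression of an operator on $\ell+K_0<n$ consecutive strands. The same applies to $y$. Lemma \ref{lem:coupling} now yields
\[
\Theta(Y')-\Theta(Y)\leq\omega(y'-y)+\frac{2c(3T+1)}{30}\leq\ell+7-\frac{3cT}{10}\leq\ell-1,
\]
which is \eqref{eq:contract}.

Since the depth is infinite, for every $j$ there is $Y\in\Irr(\cC)$ of depth $j\ell$. Applying \eqref{eq:geodesic} and \eqref{eq:contract} $j$ times gives $j\ell-K\leq\Theta(Y)\leq K+j(\ell-1)$. This is impossible for $j>2K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:finite} and Proposition \ref{prop:infinite} bound $n$ for all $P\neq TL$ with index in $[5,C]$. There are finitely many such $P$ with index in $(4,5)$. Take $k(C)$ larger than all the values of $n$ which occur.
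\end{proof}

\appendix
\section{Computations with Jones--Wenzl projections}

This appendix proves the two statements used in Section \ref{sec:infinite}, namely Lemma \ref{lem:local} and Proposition \ref{prop:family}. The first two lemmas are versions of estimates of Vaes and Vergnioux \cite{VV}. We prove them in order to have constants uniform in $\delta$. We write $1_k$ for the identity of $X^k$, and use Wenzl's recursion
\[
f_{k+1}=f_k\otimes1-\frac{[k]}{[k+1]}(f_k\otimes1)(1_{k-1}\otimes\cup\cap)(f_k\otimes1).
\]

\begin{lem}\label{lem:overlap}
For $a,k\geq0$ and $b\geq1$, $\|(f_{a+b}\otimes1_k)(1_a\otimes f_{b+k})-f_{a+b+k}\|\leq3q^b$.
\end{lem}

\begin{proof}
Let $y$ be the difference, and suppose first that $a=1$. Then $y^*y$ is a TL endomorphism of $X\otimes f_{b+k}$ vanishing on $f_{b+k+1}$, so it is a scalar on the complement $f_{b+k-1}$. Taking traces gives
\[
\|y\|^2=\frac{[b+2][b+k+1]-[b+1][b+k+2]}{[b+1][b+k]}=\frac{[k]}{[b+1][b+k]}\leq q^{2b}.
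\]
For general $a$, enlarge the second projection one strand at a time. The total error is at most $q^b+q^{b+1}+\cdots\leq3q^b$.
\end{proof}

\begin{lem}\label{lem:local}
Let $\iota:f_k\to f_a\otimes f_b$ be a TL isometry, where $k=a+b-2i$, and let $1\leq\sigma\leq b-i$. There is $\iota':X^{a-i+\sigma}\to f_a\otimes f_{i+\sigma}$ with $\|\iota'\|\leq\delta^{i/2}$ and $\|\iota-(\iota'\otimes1)f_k\|\leq3\delta^{i/2}q^\sigma$.
\end{lem}

\begin{proof}
Consider $u=(f_a\otimes f_b)(1\otimes\cup\otimes1)$ on $f_{a-1}\otimes f_{b-1}$. Expanding both projections by Wenzl's recursion and dropping the positive cross term gives $u^*u\geq\delta-2q\geq1$. Composing $i$ such maps, we find
\[
\iota=\kappa(f_a\otimes f_b)(1\otimes\cup_i\otimes1)f_k,\qquad|\kappa|\leq1,
\]
where $\cup_i$ consists of $i$ nested cups and has norm $\delta^{i/2}$. The last $b-i$ strands already lie in $f_{b-i}$. By Lemma \ref{lem:overlap} we can replace $f_b$ by $f_{i+\sigma}\otimes1$ with the stated error.
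\end{proof}

For $k\geq2$ and $i\in\mathbb{Z}/2k$, let $\ee_i$ be the orthogonal projection on the Hilbert space $P_k$ which caps the points $i,i+1$, inserts a cup there and divides by $\delta$. For a morphism, the two \emph{side caps} are the ones which join an input to an output. The next lemma is the usual gap estimate for a sum of projections, as in \cite{FNW}.

\begin{lem}\label{lem:project}
For $H\in P_k$ we have $\operatorname{dist}(H,\cL_k)^2\leq10\sum_i\|\ee_iH\|_2^2$.
\end{lem}

\begin{proof}
Non-adjacent $\ee_i$ commute, and $\|\ee_i\ee_{i+1}\|\leq\delta^{-1}$ implies $\ee_i\ee_{i+1}+\ee_{i+1}\ee_i\geq-\delta^{-1}(\ee_i+\ee_{i+1})$. So $E=\sum_i\ee_i$ satisfies $E^2\geq(1-2/\delta)E\geq E/10$. Its kernel is $\cL_k$.
\end{proof}

We next construct an almost uncappable approximate isometry on more than $n$ strands.

\begin{lem}\label{lem:B}
Let $\varepsilon\in(0,1)$. There are $t$ and $J_0$ such that, whenever $J\geq J_0$, $n\geq2J$ and $L=n+J$, there is $B:f_L\to f_{L+4t}$ with $\|B^*B-f_L\|\leq\varepsilon$ and $\|\ee_iB\|_2^2\leq\varepsilon[L+1]$ for both side caps.
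\end{lem}

\begin{proof}
Let $2\leq t\leq J$, and let $V:f_{n-t}\to f_{n+t}$ be an uncappable isometry. For $m\geq n-t$ put $V_m=f_{m+2t}(V\otimes1)f_m$. For $m<n$ simplicity gives $V_m^*V_m=\kappa_mf_m$, with $\kappa_{n-t}=1$. We have $V_{m+1}=f_{m+2t+1}(V_m\otimes1)f_{m+1}$, and bending the last output of $V_m$ preserves $\|V_m\|_2^2=\kappa_m[m+1]$. So for $m+1<n$ Wenzl's recursion gives
\[
\kappa_{m+1}\geq\kappa_m-q\,\kappa_m\frac{[m+1]}{[m+2]}\geq(1-q^2)\kappa_m\geq q\kappa_m.
\]
Hence $\kappa:=\kappa_{n-1}\geq q^{t-1}$. For $m\geq n-1$, Lemma \ref{lem:overlap} with overlap $t-1$ gives $\|V_m-(V_{n-1}\otimes1)f_m\|\leq3q^{t-1}$. Thus $\kappa^{-1/2}V_m$ is within $3q^{(t-1)/2}$ of an isometry defined on $f_m$.

Define $V'$, $V'_m$ and $\kappa'$ in the same way, with $V'$ acting on the rightmost strands, and put
\[
B=(\kappa\kappa')^{-1/2}V'_{L+2t}V_L=(\kappa\kappa')^{-1/2}f_{L+4t}(1\otimes V')f_{L+2t}(V\otimes1)f_L.
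\]
For large $t$ we have $\|B^*B-f_L\|\leq\varepsilon$. Fix such a $t$.

Let $\tilde f_m=1_1\otimes f_{m-2}\otimes1_1$. By Lemma \ref{lem:overlap}, the product of $\tilde f_m$, $f_J\otimes1$ and $1\otimes f_J$, in any order, is within $6q^{J-1}$ of $f_m$. In the formula for $B$, replace $f_L$, then $f_{L+4t}$, and then $f_{L+2t}$ by the corresponding $\tilde f$. At each stage $f_J\otimes1$ and $1\otimes f_J$ are absorbed by the remaining factors, so the result $\tilde B$ satisfies $\|B-\tilde B\|\leq18q^{J-t}$. Both morphisms are supported on $\tilde f_L$, whose trace is at most $C[L+1]$.

In $\tilde B$ the leftmost strand meets only $V$, and the rightmost only $V'$. So both side caps annihilate $\tilde B$, and for these caps $\|\ee_iB\|_2^2\leq C(18q^{J-t})^2[L+1]$. It remains to take $J_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
Let $\varepsilon\in(0,1)$ be small in terms of $\eta$, and take $t$ and $J_0$ from Lemma \ref{lem:B}. Choose an odd $r$ with $10C^{2t}(r+1)q^{2r}\leq\varepsilon$. Let $m$ be given by Lemma \ref{lem:short} with error $\varepsilon C^{-2t}$, and put $L=m+2r+2-4t$. For large $T$ we have $J_0\leq L-n\leq3T$ and $cT\geq4t$. Let $B$ be given by Lemma \ref{lem:B}. Since $BB^*\leq2f_{L+4t}$,
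\begin{equation}\label{eq:dominate}
[L+1]^{-1}\Tr(B^*yB)\leq2C^{2t}\tr_{L+4t}(y)\qquad(y\geq0).
\end{equation}

Let $e\leq f_m$ be the projection onto the summands of depth at most $m-2cT$. Write $e=\sum_iR_i^*R_i$, with partial isometries $R_i:f_m\to f_{m_i}$ and $m_i\leq m-2cT$. Decompose $Z_i=X^r\otimes f_{m_i}\otimes X^r$ by TL isometries $w_{ij}:f_{m_{ij}}\to Z_i$, and put
\[
H_{ij}=[L+1]^{-1/2}(1_1\otimes w_{ij}^*\otimes1_1)(1_{r+1}\otimes R_i\otimes1_{r+1})B.
\]
This morphism has $m_{ij}+2\leq L-cT$ outputs. It vanishes if $m_{ij}=0$, because $\Hom(f_L,X^2)=0$ for $2<L<2n-2$. We have $\sum H_{ij}^*H_{ij}=[L+1]^{-1}B^*(1\otimes e\otimes1)B$, so \eqref{eq:dominate} gives
\begin{equation}\label{eq:density}
\Big\|\sum_{i,j}H_{ij}^*H_{ij}-\frac{f_L}{[L+1]}\Big\|_1\leq3\varepsilon.
\end{equation}

Only four caps can act non-trivially on $H_{ij}$: the two side caps, and the caps on the first two and on the last two outputs. We claim that $\sum_{i,j}\|\ee H_{ij}\|_2^2\leq\varepsilon$ for each such cap $\ee$. For a side cap this follows from Lemma \ref{lem:B}, because the operators composed with $B$ act on the inner strands only and form a column contraction.

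Consider the first two outputs, the last two being symmetric. For a projection $Z$ in $TL$, define the projection
\[
\pi_Z=\tfrac12(1+1_1\otimes\lambda_Z-\lambda_{X\otimes Z})\in\End(X\otimes Z).
\]
For $Z=f_k$ it equals $1_1\otimes f_k-f_{k+1}$, and so dominates the compression of the first Jones projection. By \eqref{eq:cancel}, for every $b$,
\begin{align*}
\tr_{f_{r+1}\otimes f_b}(\pi_{X^r\otimes f_b})&=\tfrac12\big(1+\tr(\lambda_{f_r\otimes f_b})-\tr(\lambda_{f_{r+1}\otimes f_b})\big)\\
&=\sum_{k=1}^{\min(r+1,b)}\frac{[b-k+1][k]}{[b+1][r+1][r+2]}\leq(r+1)q^{2r}.
\end{align*}
Decomposing $f_{m_i}\otimes f_r$, we see that the same bound holds for $\tr_{f_{r+1}\otimes f_{m_i}\otimes f_r}(\pi_{Z_i})$.

Now apply \eqref{eq:dominate}, trace out the last strand, and use the inequality
\[
\tr_{m+2r+1}\leq(1-q^2)^{-3}\tr_{f_{r+1}\otimes f_m\otimes f_r}\leq5\tr_{f_{r+1}\otimes f_m\otimes f_r}.
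\]
The partial trace of $\pi_{Z_i}$ against $f_{r+1}$ and $f_r$ is a TL endomorphism of $f_{m_i}$, hence a scalar. This gives
\[
\sum_{i,j}\|\ee H_{ij}\|_2^2\leq10C^{2t}\sum_i\tr_m(R_i^*R_i)\,\tr_{f_{r+1}\otimes f_{m_i}\otimes f_r}(\pi_{Z_i})\leq\varepsilon,
\]
proving the claim.

Let $G_{ij}$ be the orthogonal projection of $H_{ij}$ onto the uncappable elements. By Lemma \ref{lem:project}, $\sum\|G_{ij}-H_{ij}\|_2^2\leq40\varepsilon$. By \eqref{eq:density} and the Cauchy--Schwarz inequality, $\sum G_{ij}^*G_{ij}$ is within $O(\sqrt\varepsilon)$ of $f_L/[L+1]$ in $\|\cdot\|_1$. Discarding the zero terms and normalising gives the required family.
\end{proof}

\begin{thebibliography}{BMPS}

\bibitem[AMP]{AMP} N. Afzaly, S. Morrison and D. Penneys, \emph{The classification of subfactors with index at most $5\frac14$}, Mem. Amer. Math. Soc. 284 (2023).

\bibitem[AY]{AY} M. Asaeda and S. Yasuda, \emph{On Haagerup's list of potential principal graphs of subfactors}, Comm. Math. Phys. 286 (2009).

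\bibitem[BMPS]{BMPS} S. Bigelow, S. Morrison, E. Peters and N. Snyder, \emph{Constructing the extended Haagerup planar algebra}, Acta Math. 209 (2012).

\bibitem[Bil]{Bil} Yu. Bilu, \emph{Limit distribution of small points on algebraic tori}, Duke Math. J. 89 (1997).

\bibitem[BN1]{BN1} D. Bisch and R. Nicoara, \emph{Subfactor symmetries of real Hadamard matrices}, arXiv:2611.25616.

\bibitem[BN2]{BN2} D. Bisch and R. Nicoara, \emph{Invariants of subfactors associated to Petrescu's Hadamard matrices of order 7}, arXiv:2611.25638.

\bibitem[CG]{CG} F. Calegari and Z. Guo, \emph{Abelian spiders and real cyclotomic integers of small house}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[CMS]{CMS} F. Calegari, S. Morrison and N. Snyder, \emph{Cyclotomic integers, fusion categories, and subfactors}, Comm. Math. Phys. 303 (2011).

\bibitem[CL]{CL} K. Chen and S. Liu, \emph{Diameter bounds for distance-regular graphs via long-scale Ollivier Ricci curvature}, preprint (2024).

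\bibitem[ENO]{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005).

\bibitem[FNW]{FNW} M. Fannes, B. Nachtergaele and R. F. Werner, \emph{Finitely correlated states on quantum spin chains}, Comm. Math. Phys. 144 (1992).

\bibitem[FSW]{FSW} A. Freslon, A. Skalski and S. Wang, \emph{Tracial central states on compact quantum groups}, arXiv:2407.19314.

\bibitem[J1]{J1} V. F. R. Jones, \emph{Planar algebras, I}, arXiv:math/9909027.

\bibitem[J2]{J2} V. F. R. Jones, \emph{Quadratic tangles in planar algebras}, Duke Math. J. 161 (2012).

\bibitem[JMS]{JMS} V. F. R. Jones, S. Morrison and N. Snyder, \emph{The classification of subfactors of index at most 5}, Bull. Amer. Math. Soc. 51 (2014).

\bibitem[LPW]{LPW} Z. Liu, S. Palcoux and J. Wu, \emph{Fusion bialgebras and Fourier analysis}, Adv. Math. 390 (2021).

\bibitem[Lox]{Lox} J. H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. 22 (1972).

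\bibitem[NY]{NY} S. Neshveyev and M. Yamashita, \emph{A few remarks on the tube algebra of a monoidal category}, arXiv:1511.06332.

\bibitem[NS]{NS} S.-H. Ng and P. Schauenburg, \emph{Frobenius--Schur indicators and exponents of spherical categories}, Adv. Math. 211 (2007).

\bibitem[Oll]{Oll} Y. Ollivier, \emph{Ricci curvature of Markov chains on metric spaces}, J. Funct. Anal. 256 (2009).

\bibitem[PV]{PV} S. Popa and S. Vaes, \emph{Representation theory for subfactors, $\lambda$-lattices and C$^*$-tensor categories}, Comm. Math. Phys. 340 (2015).

\bibitem[VV]{VV} S. Vaes and R. Vergnioux, \emph{The boundary of universal discrete quantum groups, exactness, and factoriality}, Duke Math. J. 140 (2007).

\bibitem[Vaf]{Vaf} C. Vafa, \emph{Toward classification of conformal theories}, Phys. Lett. B 206 (1988).

\end{thebibliography}

\end{document}
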